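\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title{Abelian schemes and curves of compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ra}{\rightarrow}
\newcommand{\ep}{\varepsilon}
\newcommand{\Pic}{\operatorname{Pic}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
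\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\begin{document}

\begin{abstract}
We show that every abelian scheme over a smooth complex curve is, after a finite base change, a quotient of the Jacobian of a family of curves of compact type. This follows from a Bertini theorem for arbitrary smooth projective families over curves.
\end{abstract}

\maketitle

\section{Introduction}
Let $\cA$ be an abelian scheme over a smooth complex curve $S$. Allowing a finite base change, is $\cA$ a quotient of a Jacobian that is itself an abelian scheme?

Over a field, Matsusaka \cite{Mat} showed that an abelian variety is generated by a curve cut out by hyperplanes; for finite fields see \cite{Gab,Poo}. Complete intersections also suffice over rings of integers, and over affine curves defined over finite fields. There the theorems of Rumely and Moret-Bailly \cite{Rum,MB} provide multisections of the complement of the discriminant. These theorems depend on Picard groups being torsion, and do not apply to complex curves. A general family of complete intersection curves in $\cA$ meets the discriminant. It acquires nonseparating nodes, and its Jacobian degenerates at points where $\cA$ does not.

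The problem is of most interest when $S$ is complete. It then asks whether every complete curve in the moduli space of abelian varieties is accounted for by a complete curve in the moduli space $M_g^{ct}$ of curves of compact type, for some $g$. In dimension at most three, every principally polarized abelian variety is the Jacobian of a curve of compact type \cite{OU}. We know of no general result in higher dimension. Arapura \cite{Ara} and Flapan \cite{Fla} study the related problem of determining the monodromy groups of complete families of smooth curves.

We answer the question affirmatively, for all $\cA$ and all $S$ (Theorem~\ref{theo:abelian}). The group structure plays no role. We prove in Theorem~\ref{theo:main} that {\em every smooth projective family over $S$ receives, after finite base change, a morphism from a family of curves of compact type that is surjective on fundamental groups of general fibers.}

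The proof replaces Lefschetz pencils by pencils whose members have cusps in place of nodes. On a surface, we take a function of the form $P(x,y)/(x-\xi)^{\ell}$, where $\partial P/\partial y$ is a square and the restriction to the ramification curve of $(x,y)$ has only odd ramification. Both requirements lead to a bounded number of quadratic equations in many variables. The description of odd ramification by squares of half-forms is due to Serre \cite{Ser}. Artebani and Pirola \cite{AP} constructed functions on curves by solving the resulting quadrics, and Brivio and Pirola \cite{BP} used this method on surfaces. Our pencil is only defined over the generic point of a parameter space, and we have no control over most of its degenerations. However, its member at infinity is essentially a cyclic cover of a complete intersection curve. We stay very close to that member wherever control is lost.

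\

The paper is organized as follows. Section~\ref{sect:review} recalls how to recognize reduction of compact type. Section~\ref{sect:quadrics} collects what we need about quadrics. The pencil is built in Section~\ref{sect:construct} and its members are analyzed in Section~\ref{sect:degen}. The main theorems are proved in Section~\ref{sect:families}.

\

Our families do have singular fibers, with separating nodes. We do not know whether smooth curves always suffice, or what happens over bases of higher dimension.

\section{Review of degenerations}
\label{sect:review}
All fields, including residue fields, have characteristic zero.

\subsection{Compact reduction}
A connected nodal projective curve is of {\em compact type} if its dual graph is a tree. Let $C$ be a smooth projective geometrically connected curve of genus $g\ge 2$ over a discretely valued field.

\begin{defi}
The curve $C$ has {\em compact reduction} if its stable reduction, over a finite extension, is of compact type.
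\end{defi}
Equivalently, its Jacobian has potentially good reduction \cite{DM}, \cite[\S 9.2]{BLR}.

Consider a flat model, not necessarily proper, of a curve birational to $C$, defined over a finite extension. We call a generically reduced component of its geometric special fiber a {\em limit} of $C$. Two limits are identified if they define the same valuation. The genus of a limit means its geometric genus.

\begin{prop} \label{prop:count}
Suppose that the genera of some distinct limits of $C$ add up to at least $g$. Then $C$ has compact reduction, and these limits include all the components of positive genus of the stable reduction.
\end{prop}
\begin{proof}
A limit that does not appear in the stable reduction is rational. Moreover, $g$ is the sum of the genera of the components of the stable reduction and the first Betti number of its dual graph.
\end{proof}

\subsection{Cyclic covers}
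The following covers have compact reduction however their branch points collide.

\begin{prop} \label{prop:cyclic}
Let $H$ be a curve with good reduction. Let $\eta$ be a rational function on $H$ with divisor $z_1+\cdots+z_{\nu}-\nu o$, where the points are distinct. If $\ell>\nu$ is prime then the cover $w^{\ell}=\eta$ has compact reduction.
\end{prop}
\begin{proof}
After a field extension, take the minimal semistable model of $H$ that dominates the smooth model and on which $z_1,\ldots,z_{\nu},o$ specialize to distinct smooth points. Its special fiber is the smooth reduction $\bar H$ with trees of rational curves attached, and the ends of these trees carry marked points. The cover specializes to an admissible cover of this curve \cite[\S 4]{HM}.

Each node divides the special fiber into two parts. Let $\nu'$ be the number of $z_i$ on the part not containing $o$. The monodromy at the node is $\pm\nu'$ modulo $\ell$, so the cover is totally ramified there unless $\nu'=0$. If $\nu'=0$ then this part has no marked points, so it equals $\bar H$. After scaling, $\eta$ then reduces to a nonzero constant on $\bar H$. Hence the preimage of $\bar H$ consists of $\ell$ disjoint copies of it, each containing one node.

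All other nodes have one preimage. All other components contain a point of total ramification, so they have irreducible preimage. Thus the dual graph of the cover is a tree.
\end{proof}

\section{Systems of quadrics}
\label{sect:quadrics}

\subsection{Quadrics of large rank}
Let $F$ be an algebraically closed field, or the function field of a curve over one. By the theorem of Tsen and Lang \cite{Lan}, any $r$ quadratic forms over $F$ in more than $2r$ variables have a nontrivial common zero. By induction, they vanish on a subspace of any given dimension once the number of variables is large enough.

Let $q:V\ra F^r$ be a polynomial map of degree at most two, with quadratic part $B(v,v)$ for a symmetric bilinear map $B$. The {\em rank} of $q$ is the least rank of $\mu\circ B$, where $\mu$ ranges over nonzero linear forms on $\bar F^r$.

\begin{prop} \label{prop:quadrics}
Suppose the rank of $q$ is sufficiently large in terms of $r$. Then $\cQ=\{q=0\}$ is a geometrically irreducible $F$-rational variety of codimension $r$, and $q$ is submersive at its generic point. It is not contained in a hyperplane of $V_{\bar F}$.
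\end{prop}
\begin{proof}
If the rank is $\rho$ then the union of the radicals of the forms $\mu\circ B$ has codimension at least $\rho-r+1$. A general subspace of dimension $\rho-r+1$ meets it only at the origin. Inside such a subspace, choose $W$ of dimension $2r+1$ with $B(W,W)=0$.

For each $\mu$ the induced map $V\ra W^{\vee}$ is surjective. Hence the set of $v$ for which $dq_v:W\ra F^r$ is not surjective has codimension at least $r+2$, and it contains no component of $\cQ$. We have
$$q(v+w)=q(v)+dq_v(w), \qquad w\in W.$$
Thus the rest of $\cQ$ is an affine bundle over a dense open subset of $V/W$. For the last assertion, apply this to the restriction of $q$ to a hyperplane, which lowers the rank by at most two.
\end{proof}
In particular, the open subset of $\cQ$ where $q$ is submersive satisfies weak approximation.

\subsection{Two rank estimates}
Here the ground field is algebraically closed.

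\begin{prop} \label{prop:curve}
Let $R$ be a smooth projective curve of genus $\gamma$. Let $\cL$ be a line bundle of degree at least $2\gamma+\rho+1$, and $\cL^2\subset\cM$ an inclusion of line bundles. Suppose that $E\subset H^0(\cM)$ is a subspace with
$$E+H^0(\cL^2(-Y))=H^0(\cM)$$
for all effective divisors $Y$ of degree at most $\rho$. Then the squaring map $H^0(\cL)\ra H^0(\cM)/E$ has rank greater than $\rho$.
\end{prop}
\begin{proof}
Let $\mu$ be a linear form on $H^0(\cM)$ vanishing on $E$. Suppose that the radical $V\subset H^0(\cL)$ of the corresponding quadric has codimension at most $\rho$. Then $\dim V\ge\gamma+2$. If $Y$ is the base divisor of $V$, it follows that $\cL(-Y)$ is nonspecial and $\deg Y\le\rho$.

Green's lemma \cite[Th.~4.e.1]{Gre} says that, for a base point free $V\subset H^0(\cL')$, the map $V\otimes H^0(\cL)\ra H^0(\cL'\otimes\cL)$ is surjective if $h^1(\cL\otimes\cL'^{-1})\le\dim V-2$. It applies to $\cL'=\cL(-Y)$. So $\mu$ vanishes on $H^0(\cL^2(-Y))$, and $\mu=0$.
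\end{proof}

The next proof is the classical argument for Pad\'e approximants of logarithms.

\begin{prop} \label{prop:pade}
Let $y_1,\ldots,y_r$ be distinct scalars, and let $c_1,\ldots,c_r$ be scalars with sum zero, not all zero. For a polynomial $w$ put
$$\mu(w)=\sum_a c_a\int_0^{y_a}w\,dy.$$
The polynomials $s$ of degree at most $m$ such that $\mu(sw)=0$ whenever $\deg w<m$ form a space of dimension at most $r-1$.
\end{prop}
\begin{proof}
The series $M=\sum_{i\ge0}\mu(y^i)y^{-i-1}$ has derivative $-\sum_a c_a/(y-y_a)$. If $s\neq0$ is such a polynomial then $sM=Q+O(y^{-m-1})$ for a polynomial $Q$. The rational function $(M-Q/s)'$ has a nonzero residue, so it is not zero. It vanishes at infinity to order at least $m+\deg s+2$, and its denominator has degree at most $r+2\deg s$. Hence $\deg s\ge m+2-r$.
\end{proof}

\section{Construction of the pencil}
\label{sect:construct}

\subsection{Set-up}
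\label{subsect:setup}
Let $k$ be an uncountable algebraically closed field. Let $X$ be a smooth projective surface over $k$ with a fibration $x:X\ra\bP^1$ satisfying the following:
\begin{itemize}
\item{there is a section $\sigma$ with $\sigma^2=-1$;}
\item{the fibers $H_a$ are integral, of arithmetic genus $h$;}
\item{the singular fibers lie over points $\xi_i\neq\infty$, and each has a single node $p_i$;}
\item{the number of singular fibers is positive and even.}
\end{itemize}
By Nakai's criterion, $\sigma+H_a$ is the pullback of an ample class $M$ on the surface $X'$ obtained by contracting $\sigma$. Fix a large odd integer $\delta$ and a general $y\in H^0(X',\delta M)$. We obtain a finite morphism
$$\pi=(x,y):U=X\setminus\sigma\ra\operatorname{Tot}(\cO_{\bP^1}(\delta)),$$
and $y$ has a pole of order $\delta$ along $\sigma$. The ramification curve $R\subset U$ is complete. It lies in the ample class $K_{X'}+(\delta+2)M$, so it is connected. Since $\delta M$ separates jets, we may assume that:
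\begin{itemize}
\item{$R$ is smooth, has degree $d\ge5$ over $\bP^1$, and is birational to its image $\Delta$;}
\item{at $p_i$, the function $y$ is a local coordinate on $R$ and $x|_R$ is simply ramified;}
\item{at the other points of $R$ over $\xi_i$, the map $x|_R$ is unramified and $y\neq y(p_i)$.}
\end{itemize}
The second condition holds as soon as $dy$ is nonzero on both branches of the node.

Fix a finite set $\Sigma\subset\bP^1$, containing $\infty$ and the $\xi_i$, outside which $\Delta\ra\bP^1$ is \'etale. At points of $R$ not over $\Sigma$ there are formal coordinates $x,u$ on $X$ with $y=y_1(x)+u^2$.

Write the ramification divisor of $x|_R$ as $G+\sum_i p_i$. The degree of $G$ is even, so there is a line bundle $\Theta$ on $R$ with
$$\Theta^2\simeq\omega_R(-G).$$
At $p_i$ we have $dx=0$ and $dy\neq0$ on $X$. At the other points of $R$, we have $dx\neq0$ and $dy$ is a multiple of $dx$. This gives the following criterion.
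\begin{enumerate}
\item[$(\ast)$]{A function of $x$ and $y$ is noncritical on $U$ at $q\in R$ if and only if the differential of its restriction to $R$ generates $\omega_R(-G)$ at $q$.}
\end{enumerate}

Give $x$ and $y$ the weights $1$ and $\delta$. We regard polynomials of weight at most $n$ as sections of the pullback of $\cO_{\bP^1}(n)$. Congruences modulo multiples of $\Sigma$ are meant in this sense, so they include conditions at $x=\infty$.

\subsection{Polynomials with square derivative}
Consider the vector bundles on $\bP^1$
$$\cV=\bigoplus_{0\le i<m}\cO(-i\delta)\,y^i,\qquad\cN=(x_*\cO_{\Delta}/\cO)(\delta).$$
The second has rank $d-1$. For polynomials $v,w$ of weights at most $n_1,n_2$, let
$$B(v,w)\in H^0(\cN(n_1+n_2))$$
be the class of $\int_0^y vw\,dy$. Fix $m\ge3d+2$ so large that $\cV$ has a subbundle $\cW$ of rank $4d$ with $B(\cW,\cW)=0$. This is possible by the theorem of Tsen and Lang for $k(x)$.

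The integer $n$ will be large, and we put
$$\ell=2n+\delta.$$

\begin{prop} \label{prop:initial}
There is an integer $N_1$ such that, for all large $n$, there is a polynomial $v_*\in y^m+H^0(\cV(n))$ with the following properties. The map
$$B(v_*,-):\cW(n)\ra\cN(2n)$$
has image $\cI$ containing $\cN(2n)(-N_1\Sigma)$, and its kernel $\cK$ satisfies
\begin{equation} \label{eq:vanish}
H^1(\cK(-2|\Sigma|-3))=0.
\end{equation}
Moreover, there is a polynomial $P_0$ of weight at most $\ell$ with $\partial_yP_0=v_*^2$, and
\begin{enumerate}
\item[(a)]{the coefficient of $x^{n-\delta(m-1)}y^{m-1}$ in $v_*$ is nonzero;}
\item[(b)]{$P_0(\xi_i,y)$ has simple roots, $y(p_i)$ is one of them, and no other lies on $\Delta$;}
\item[(c)]{$P_0/(x-\xi_i)^{\ell}$ has no critical points on $U$ over $\Sigma\setminus\{\xi_i\}$.}
\end{enumerate}
\end{prop}
\begin{proof}
Let $a\notin\Sigma$ and let $\mu$ be a nonzero linear form on the fiber $\cN_a$. By Proposition~\ref{prop:pade}, the map $\cV_a\ra\cW_a^{\vee}$ given by $\mu\circ B$ has rank at least $3d+1$. Nonzero linear forms on $\cN_a^3$, up to scalar, depend on $3d-4$ parameters. Thus the triples in $(y^m+\cV_a)\times\cV_a\times\cV_a$ for which the induced map $\cW_a\ra\cN_a^3$ is not surjective have codimension at least two.

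Put $n_0=\delta m$. Choose very general $v_0\in y^m+H^0(\cV(n_0))$ and $v_1,v_2\in H^0(\cV(n_0))$. Then
$$\beta=(B(v_0,-),B(v_1,-),B(v_2,-)):\cW\ra\cN(n_0)^3$$
is surjective outside $\Sigma$. Choose $N_1$ so that its image contains $\cN(n_0)^3(-N_1\Sigma)$.

Write $n-n_0=n'+n''$ with $|n'-n''|\le1$, and set
$$v_*=v_0+x^{n'}v_1+x^{n-n_0}v_2.$$
Then $B(v_*,-)$ is the composite of $\beta$ with the surjection
$$(1,x^{n'},x^{n-n_0}):\cN(n+n_0)^3\ra\cN(2n).$$
This gives the assertion on $\cI$. The kernel of this surjection is
$$\cN'=\cN(2n_0+n')\oplus\cN(2n_0+n'').$$
So $\cK$ contains, with finite colength, an extension of $\cN'(-N_1\Sigma)$ by $(\ker\beta)(n)$. Hence (\ref{eq:vanish}) holds for large $n$.

Condition (a) holds since $v_2$ is general. Let $P_0=\int_0^yv_*^2\,dy+c_0(x)$, where the values $c_0(\xi_i)$ are chosen so that $P_0(p_i)=0$. Then (b) is an open condition on the monic polynomial $v_*(\xi_i,y)$. It is satisfied by $(y-a)^m$ for general $a$, so it holds for every $n$ by our very general choice.

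For (c), note that $dx\wedge dP_0$ vanishes at only finitely many points of $U$ over $\Sigma$. The nodes are not critical, because $v_*$ is nonzero there by (b). At the other points $dx\neq0$, and it suffices to choose the first derivatives of $c_0$ along $\Sigma$ generally.
\end{proof}

Choose $N_2$ so that $\cO_R/\cO_{\Delta}$ is annihilated by the ideal of $N_2\Sigma$. Put $N=N_1+N_2+2$ and consider the following divisors on $R$:
$$D=x^*(N\Sigma),\qquad D_0=D_{\mathrm{red}},\qquad A=G+D.$$
They have the same support and do not depend on $n$.

\subsection{Odd ramification}
Let $\xi$ be transcendental over $k$. Put $t=x-\xi$, and let $T$ be the divisor $t=0$ on $R$. Since $\xi$ will be specialized to the $\xi_i$, we need solutions that stay integral there.

\begin{prop} \label{prop:odd}
For all large $n$ there exist a finite extension $F/k(\xi)$ and sections $c\in H^0(\bP^1_F,\cO(\ell))$ and $\psi\in H^0(R_F,\cO(\ell))$ such that:
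\begin{enumerate}
\item{$\psi\equiv P_0+c$ modulo $D$;}
\item{$\psi$ has no zeros on $T$, and the zeros of $d(\psi/t^{\ell})$ outside $D$ have even order;}
\item{$(P_0+c)/t^{\ell}$ has no critical points on $U$ over $\Sigma$;}
\item{at each place $\fp$ of $F/k$ over $\xi=\xi_i$, both $c$ and $\psi$ are integral, and $c(\xi_i)\equiv0$ modulo $\fp$.}
\end{enumerate}
\end{prop}
\begin{proof}
{\em Step 1: a local solution at $p_i$.}
Choose a formal coordinate $u$ on $R$ at $p_i$ with $x-\xi_i=u^2$, and write $\xi-\xi_i=\ep^2$. Then $t=u^2-\ep^2$ and
$$d(\chi/t^{\ell})=t^{-\ell-1}\,\nabla\chi\,du,\qquad\nabla\chi:=t\chi'-2\ell u\chi.$$
By (b), we have $P_0|_R=\alpha u+O(u^2)$ with $\alpha\neq0$. For constants $a_0,a_1$ we find
\begin{align*}
u^{-1}\nabla(P_0+a_0+a_1t)={}&\alpha\left((1-2\ell)u-\ep^2/u\right)\\
&-2\ell a_0+(2-2\ell)a_1t+\cdots.
\end{align*}
The omitted terms lie in $(u,\ep)^2\subset k[[u,\ep]]$ and do not involve $a_0,a_1$. The derivative of the first term vanishes at
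$$u_0=\ep/\sqrt{2\ell-1}.$$
So there is an $a_1\in k[[\ep]]$ making the derivative of the whole expression vanish at $u_0$, and then an $a_0\in\ep k[[\ep]]$ making the expression itself vanish there.

We have $u_0\neq0$ and $t(u_0)\neq0$. Hence $\nabla\chi$ and its derivative take arbitrary values at $u_0$ as $\chi$ ranges over $u^{2N+2}k((\ep))[u]$. Consequently, if $\chi_1\in k[[u,\ep]]$ is divisible by a high power of $\ep$, there is a $\chi_2\in\ep u^{2N+2}k[[u,\ep]]$ such that
$$\psi_{\mathrm{loc}}=P_0+a_0+a_1t+\chi_1+\chi_2$$
still has $\nabla\psi_{\mathrm{loc}}$ vanishing doubly at $u_0$. Modulo $\ep$, the series $\nabla\psi_{\mathrm{loc}}$ is $u^2$ times a unit. By Weierstrass preparation,
\begin{equation} \label{eq:square}
\nabla\psi_{\mathrm{loc}}=(u-u_0)^2\cdot(\text{unit}),
\end{equation}
which is a square in $k[[u,\ep]]$.

\smallskip
{\em Step 2: the choice of $c$.}
Let $F_1$ be obtained from $k(\xi)$ by adjoining all the $\sqrt{\xi-\xi_i}$. Its completion at a place $\fp$ over $\xi_i$ is $k((\ep))$. Take a section $c_{\fp}$ of $\cO_{\bP^1}(\ell)$ over $k[[\ep]]$ that is congruent to $a_0+a_1t$ modulo $(x-\xi_i)^{N+1}$ and vanishes doubly along $\Sigma\setminus\{\xi_i\}$. By weak approximation, choose $c$ over $F_1$ very close to every $c_{\fp}$. Step~1, with $\chi_1=c-c_{\fp}$, gives
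$$\psi_{\mathrm{loc}}\equiv P_0+c\pmod{u^{2N+2}}.$$

To check (3), fix one such place $\fp$. The only possible critical points are the finitely many $k$-points over $\Sigma$ where $dx\wedge dP_0=0$. Those not over $\xi_i$ are excluded by reducing modulo $\fp$ and using (c). The node $p_i$ is excluded since $v_*(p_i)\neq0$. At the remaining ones $P_0\neq0$ by (b), so $t\,d(P_0+c)-\ell(P_0+c)\,dx$ is nonzero modulo $\fp$.

Put $\varphi_0=(P_0+c)/t^{\ell}$, a function on $R$. By (3) and $(\ast)$, the form $d\varphi_0$ generates $\Theta^2$ at each point of $D$. Let $F/F_1$ be a finite extension over which it has a formal square root $\theta_0$ at each of these points.

\smallskip
{\em Step 3: the quadrics.}
Put $b=(\ell+1)/2$ and
\begin{align*}
\cL&=\Theta(bT-D),\\
\Omega&=H^0(\omega_R((\ell+1)T-A)),\\
\cF&=H^0(\cO_R(\ell T-A-D_0)).
\end{align*}
The sections $\theta$ of $\Theta(bT)$ with $\theta\equiv\theta_0$ modulo $D$ form an affine space under $H^0(\cL)$. For these, $\theta^2-d\varphi_0\in\Omega$. Let $\cQ$ be the subvariety where
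\begin{equation} \label{eq:exact}
\theta^2-d\varphi_0\in d\cF.
\end{equation}
By Riemann--Roch, the number $\dim\Omega/d\cF$ of equations does not depend on $n$.

Their rank tends to infinity with $n$. Indeed, the only obstruction to integrating a form locally is its residue, and the poles along $T$ are allowed to have order $\ell+1$. So if $Y$ has bounded degree and $n$ is large, each element of $\Omega$ has local primitives modulo $\cL^2(-Y)$. By Riemann--Roch, an element of $\cF$ has the required jets. Thus Proposition~\ref{prop:curve} applies, and $\cQ$ satisfies the conclusions of Proposition~\ref{prop:quadrics}.

A point of $\cQ$ determines a unique $\varphi\in\varphi_0+\cF$ with $d\varphi=\theta^2$. The section $\psi=t^{\ell}\varphi$ satisfies (1). It satisfies (2) if $\theta$ lies outside finitely many hyperplanes. By weak approximation, it remains to find, for each place $\fp$ over $\xi_i$, a point of $\cQ(F_{\fp})$ at which $\psi$ is integral and the equations are submersive.

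\smallskip
{\em Step 4: local points.}
Let $\Lambda\subset F_{\fp}$ be the valuation ring. On $R_{\Lambda}$ write $T=T'+T''$, where $T''$ specializes to $2p_i$ and $T'$ has degree $d-2$.

At each point $q$ of $D$ in the special fiber, let $\varphi_q$ be the formal germ of $\varphi_0$ if $q\neq p_i$, and let $\varphi_{p_i}=\psi_{\mathrm{loc}}/t^{\ell}$. Then $d\varphi_q=\theta_q^2$ for a formal section $\theta_q$ of $\Theta(bT)$ over $\Lambda$. For $q=p_i$ this is (\ref{eq:square}). For the other $q$, the form $d\varphi_q$ generates $\Theta(bT)^2$, by (b) if $q$ lies over $\xi_i$ and by (c) and $(\ast)$ otherwise. Choose signs so that $\theta_q\equiv\theta_0$ modulo $D$ over $F_{\fp}$.

We now prescribe the whole polar part along $T''$. Over $\Lambda$, put
\begin{align*}
\cL_1&=\Theta(bT'-bT''-D),\\
\Omega_1&=H^0(\omega_R((\ell+1)T'-A)),\\
\cF_1&=H^0(\cO_R(\ell T'-A-D_0)).
\end{align*}
Since $d\ge5$, the three line bundles have large degree. So there is a $\varphi_1\in H^0(\cO_{R_{\Lambda}}(\ell T))$ agreeing with each $\varphi_q$ modulo $\cO_R(\ell T'-A-D_0)$. Likewise, the sections $\theta$ of $\Theta(bT)$ agreeing with each $\theta_q$ modulo $\cL_1$ form an affine space over $\Lambda$. For these we have $\theta^2-d\varphi_1\in\Omega_1$. The map $d:\cF_1\ra\Omega_1$ is injective modulo $\fp$, so its cokernel is free, of rank independent of $n$. We solve
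\begin{equation} \label{eq:local}
\theta^2-d\varphi_1\in d\cF_1.
\end{equation}

Work modulo $\fp$. Now $T'$ is a reduced divisor contained in $D_0$, so $d\cF_1$ lies in $H^0(\cM)$, where $\cM=\omega_R(\ell T'-A)$. At $q\in T'$ the section $\theta_q$ is a generator. Hence $\theta^2-d\varphi_1$ lies in $H^0(\cM)$ precisely when $\theta-\theta_q\in\cL_1(-q)$ for all $q\in T'$. Thus $d-2$ of the equations are independent and affine linear.

On the subspace they define, the other equations have quadratic part
$$H^0(\cL_1(-T'))\ra H^0(\cM)/d\cF_1.$$
This has large rank, by the argument of Step~3. To see this, let $Y$ have bounded degree. The quotient of $\cM$ by $\cL_1(-T')^2(-Y)$ has bounded length at the poles of $\cM$, so local primitives exist. Its total length is $2\ell+O(1)$, while the bundle defining $\cF_1$ has degree $(d-2)\ell+O(1)$, so they come from $\cF_1$.

By Proposition~\ref{prop:quadrics}, the system (\ref{eq:local}) has a solution modulo $\fp$ at which it is submersive. Hensel's lemma lifts this to a solution $\theta$ over $\Lambda$. We obtain $\theta^2=d\varphi$ with $\varphi\in\varphi_1+\cF_1$. Then $t^{\ell}\varphi$ is integral, and $\varphi\in\varphi_0+\cF$ over $F_{\fp}$. So $\theta\in\cQ(F_{\fp})$.

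It remains to see that multiplication by $\theta$ maps $H^0(\cL)$ onto $\Omega/d\cF$, over $F_{\fp}$. It maps $H^0(\cL_1)$ onto $\Omega_1/d\cF_1$ by submersivity. Since $u_0\neq\pm\ep$, the section $\theta$ generates $\Theta(bT)$ along $T''$. So it also induces an isomorphism
$$H^0(\cL)/H^0(\cL_1)\simeq\Omega/\Omega_1,$$
both sides being spaces of sections over $(\ell+1)T''$.
\end{proof}

\subsection{Critical points}
From now on $n$ is large and $\ell=2n+\delta$ is prime. We extend $\psi$ from $R$ to the surface.

\begin{prop} \label{prop:extend}
There are polynomials $s\in y^m+H^0(\cV(n))_F$ and $P\in F[x,y]$, the latter of weight at most $\ell$, such that:
\begin{enumerate}
\item{$\partial_yP=s^2$ and $P|_R=\psi$;}
\item{$s\equiv v_*$ and $P\equiv P_0+c$ modulo $2\Sigma$;}
\item{$s$ and $P$ are integral at all places over the $\xi_i$;}
\item{$P(\xi,y)$ has simple roots, none of them on $\Delta$;}
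\item{at each critical point of $f=P/t^{\ell}$ on $U\setminus H_{\xi}$ there are formal coordinates in which $f$ is a constant plus $u_1^2+u_2^{2a+1}$, for some $a\ge1$.}
\end{enumerate}
\end{prop}
\begin{proof}
Consider the $v\in y^m+H^0(\cV(n))$ congruent to $v_*$ modulo $N\Sigma$. By Nakayama's lemma, $B(v,-):\cW(n)\ra\cN(2n)$ has image $\cI$ near $\Sigma$. So for $v$ in an open neighborhood $\cU$ of $v_*$, it has image $\cI$ everywhere and its kernel $\cK_v$ satisfies (\ref{eq:vanish}).

By the choice of $N$, the section $\psi$ descends to $\Delta$, and its class $[\psi]\in H^0(\cN(2n))$ is congruent to $B(v,v)$ modulo $(N_1+2)\Sigma$. The difference is therefore a section of $\cI(-2\Sigma)$. By (\ref{eq:vanish}) we can solve
\begin{equation} \label{eq:linear}
2B(v,w)=[\psi]-B(v,v),\qquad w\in H^0(\cW(n)(-2\Sigma)).
\end{equation}
Since $B(w,w)=0$, the polynomial $s=v+w$ satisfies $B(s,s)=[\psi]$. Thus there is a unique $P$ satisfying (1), and it satisfies (2).

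Let $\cT\ra\cU$ be the vector bundle, defined over $k$, with fibers $H^0(\cK_v(-2\Sigma))$. After shrinking $\cU$, the linear map in (\ref{eq:linear}) has a right inverse that is defined over $k$ and regular in $v$. It identifies the variety of solutions $(v,w)$ with $\cT_F$. At a $k$-point of $\cT$, the coefficients of $s$ and $P$ are polynomials over $k$ in those of $\psi$, which gives (3). The $k$-points are dense in $\cT_{\bar F}$, so it suffices to prove (4) and (5) for a general point of $\cT_{\bar F}$.

Fix $x_0\notin\Sigma$. Let $J$ be the variety of $2$-jets at $x_0$ of solutions of $B(s,s)=[\psi]$ for which $B(s,-):\cW_{x_0}\ra\cN_{x_0}$ is surjective. We claim that $\cT_{\bar F}\ra J$ is smooth. The jet of $v$ varies freely as $n$ is large. For fixed $v$, every solution of (\ref{eq:linear}) in $2$-jets lifts to a global one, by (\ref{eq:vanish}). So the map to pairs of jets satisfying (\ref{eq:linear}) is smooth. The substitution $s=v+w$ identifies these pairs with the product of $J$ and the space of jets of $w$, and the claim follows.

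Let $y_1,\ldots,y_d$ be the points of $\Delta$ over $x_0$, and let $y_0$ be another value of $y$. Consider the map
$$y^m+\cV_{x_0}\ra\cN_{x_0}\times\bA^3,\quad
s\mapsto\Bigl(B(s,s),\int_{y_1}^{y_0}s^2dy,\ s(y_0),\ \partial_ys(y_0)\Bigr).$$
If it is not submersive at $s$, there is a nonzero $\mu$ as in Proposition~\ref{prop:pade}, for the points $y_0,\ldots,y_d$, such that $w\mapsto\mu(sw)$ is a combination of $w(y_0)$ and $\partial_yw(y_0)$. For each $\mu\in\bP^{d-1}$, the monic $s$ with this property depend on at most $d+1$ parameters. So the critical locus has dimension at most $2d$. As $m\ge3d+2$, it has codimension at least three in each fiber of $s\mapsto B(s,s)$. Hence, outside a subset of $J$ of codimension at least three, the $2$-jets of the functions
$$P(x,y_0),\qquad s(x,y_0),\qquad\partial_ys(x,y_0)$$
define a smooth map to $\bA^9$. The same argument shows that $s(x_0,y_1)=0$ has positive codimension in $J$.

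Take $x_0=\xi$. A multiple root of $P(\xi,y)$ at $y_0$ means $P=s=0$, which is two conditions. There are no roots on $\Delta$, since $\psi$ has no zeros on $T$. This proves (4).

Now take $x_0\neq\xi$. The point $(x_0,y_0)$ is critical for $f$ when $s=\partial_xf=0$. Since $\partial_yf=s^2/t^{\ell}$, it is then of type $u_1^2+u_2^3$ unless $\partial_ys\cdot\partial_x^2f=0$. Failure imposes three conditions, and $(x_0,y_0)$ depends on two parameters. So in general all critical points outside $\Delta$ are ordinary cusps, and $\pi$ is \'etale over them.

A critical point over $\Delta$ lies over one of the finitely many zeros of $d\varphi$, where $\varphi=\psi/t^{\ell}$. In general $s$ is nonzero at those not over $\Sigma$. The critical point is then on $R$, and near it
$$f=\varphi(x)+u^2\cdot(\text{unit}).$$
This has the required form because $d\varphi$ vanishes to even order. Finally, there are no critical points over $\Sigma$, by (2) and Proposition~\ref{prop:odd}(3).
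\end{proof}

\section{Degenerations of the pencil}
\label{sect:degen}
We keep the notation of Section~\ref{sect:construct}, and put
$$e=2m+1,\qquad\nu=\delta e,\qquad j=n-\delta m.$$
Then $\ell=\nu+2j$. As $\ell$ is prime, $2j$ is coprime to $\nu$ and to $\delta$. The polar divisor of $f$ on $X_F$ is $\ell H_{\xi}+\nu\sigma$. Let $C_{\lambda}$ be the member $f=\lambda$ of the corresponding pencil, and let $C$ be the normalization of the generic member, a curve over $F(\lambda)$.

\begin{theo} \label{theo:pencil}
The pencil has the following properties:
\begin{enumerate}
\item{Over $\bar F$, its resolution has a section and has connected fibers, of genus $g\ge2$.}
\item{$C$ has compact reduction at every closed point of $\bP^1_F$.}
\item{At $\lambda=\infty$, the components of positive genus of the stable reduction are among the following: a curve defined over $\bQ$, and a cyclic cover of $H_{\xi}$ with branching as in Proposition~\ref{prop:cyclic}.}
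\item{If $\fp$ is a place of $F/k$ over some $\xi_i$, then $C$ has compact reduction at the Gauss extension of $\fp$ to $F(\lambda)$.}
\end{enumerate}
\end{theo}
\begin{proof}
By Proposition~\ref{prop:extend}(4), the function $P$ has $\nu$ simple zeros on $H_{\xi}$, and a pole of order $\nu$ at $\sigma\cap H_{\xi}$. Near each zero, $f=u/t^{\ell}$ for local coordinates $t,u$. These are base points at which every $C_{\lambda}$ with $\lambda\neq\infty$ is smooth. The last exceptional curve over each is a section of the resolved pencil. It maps onto the base of the Stein factorization, so the fibers are connected.

Since $s$ is monic, $C_{\lambda}$ meets $\sigma$ only over $x=\infty$. There we use formal coordinates $\tau=1/x$ and $z$, with $y/x^{\delta}=z^{-\delta}$. Let $a\neq0$ be the coefficient in Proposition~\ref{prop:initial}(a). The equation of $C_{\lambda}$ is
\begin{equation} \label{eq:infinity}
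\frac{\tau^{2j}}{e}+\frac{2a\tau^jz^{\delta}}{e-1}+\frac{a^2z^{2\delta}}{e-2}+\cdots=\lambda z^{\nu}(1-\xi\tau)^{\ell}.
\end{equation}
The omitted terms do not involve $\lambda$. They have higher weight than those displayed on the left, as does $z^{\nu}$, when $\tau$ and $z$ are given the weights $\delta$ and $j$. The displayed quadratic form $q(\tau^j,az^{\delta})$ has distinct roots, because $(e-1)^2\neq e(e-2)$. So for every finite $\lambda$ there are two branches, each of type $\tau^j=z^{\delta}$, meeting with multiplicity $\delta j$. This singularity lowers the genus by $(\delta-1)(j-1)+\delta j$. The general member has no other singularities, and adjunction gives
\begin{equation} \label{eq:genus}
2g-2=2\nu\ell-\nu^2-\nu+\ell(2h-2)-2(\delta-1)(j-1)-2\delta j.
\end{equation}

\smallskip
{\em Finite values.}
Let $\lambda_0\in\bar F$. The other singularities of $C_{\lambda_0}$ are unibranch, of types $u_1^2+u_2^{2a_i+1}$, by Proposition~\ref{prop:extend}(5). So $C_{\lambda_0}$ is reduced, and the genera of its components add up to at least $g-\sum a_i$. Rescaling the coordinates at the $i$-th singularity gives a further limit
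$$u_1^2+u_2^{2a_i+1}=1,$$
of genus $a_i$. Proposition~\ref{prop:count} shows that the reduction is compact.

\smallskip
{\em The value $\infty$.}
Substitute $\lambda=\kappa^{-\ell}$ and $t=\kappa w$, and set $\kappa=0$. We obtain the limit $w^{\ell}=P|_{H_{\xi}}$. This is the cyclic cover in (3), and its genus $g_1\ge2$ satisfies
$$2g_1-2=\ell(2h-2)+(\nu+1)(\ell-1).$$

In (\ref{eq:infinity}), substitute $\lambda=\kappa^{-j(\nu-2\delta)}$ and replace $\tau,z$ by $\kappa^{\delta}\tau,\kappa^jz$. This gives a second limit
$$q(\tau^j,az^{\delta})=z^{\nu}.$$
After scaling the variables we may take $a=1$, so this curve is defined over $\bQ$. Its Newton polygon has vertices $(2j,0)$, $(0,2\delta)$, $(0,\nu)$. It is smooth in the torus, being a level set of a weighted homogeneous function of nonzero weight, and its edge polynomials have simple roots. So it is irreducible, and its genus $g_2$ is the number of interior lattice points \cite{Kho}. The polygon has area $j(\nu-2\delta)$ and has $\nu-2\delta+3$ lattice points on its boundary. Pick's formula gives
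$$2g_2=(2j-1)(\nu-2\delta)-1.$$
Putting $\ell=\nu+2j$ in (\ref{eq:genus}), we find that $g=g_1+g_2$. With Proposition~\ref{prop:count}, this completes the proofs of (1), (2), and (3).

\smallskip
{\em The places $\fp$.}
The polynomial $P$ is integral at $\fp$, and its reduction $\bar P$ satisfies $\bar P(\xi_i,y)=P_0(\xi_i,y)$. Consider the curve
$$\bar P=\lambda(x-\xi_i)^{\ell}$$
over $k(\lambda)$. It is smooth in $U\setminus H_{\xi_i}$, by generic smoothness. By Proposition~\ref{prop:initial}(b) it meets $H_{\xi_i}$ transversally away from $p_i$, and it is smooth at $p_i$, where $d\bar P=v_*^2\,dy\neq0$. Its divisor class and its singularity on $\sigma$ are as before. So the genera of its components add up to at least $g$, and (4) follows from Proposition~\ref{prop:count}.
\end{proof}

\section{Families over curves}
\label{sect:families}
Let $S$ be a smooth connected complex curve, complete or not. Write $K=\bC(S)$ and $k=\bar K$.

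\subsection{A preliminary reduction}
\begin{prop} \label{prop:cut}
Let $\cZ\ra S$ be flat and projective, with smooth generic fiber and normal connected fibers of dimension $r\ge3$. Then there are a family of complete intersection surfaces $\cX\subset\cZ$, with smooth generic fiber, and a pencil of curves $H_{a,\xi}\subset\cX_a$, for $(a,\xi)\in S\times\bP^1$, such that:
\begin{itemize}
\item{blowing up the base points of the pencil on $\cX_k$ gives a fibration as in Section~\ref{subsect:setup};}
\item{the closed set $\Gamma\subset S\times\bP^1$ where $H_{a,\xi}$ is not a smooth curve has finite fibers over $S$.}
\end{itemize}
\end{prop}
\begin{proof}
Embed $\cZ$ in the product of $S$ and a projective space. Cut it with $r-2$ general quartics having complex coefficients.

For a smooth fiber $\cZ_a$, consider pairs consisting of such quartics and a point where they fail to meet transversally on $\cZ_a$. These form a variety of dimension one less than that of the parameter space. So the quartics with infinitely many such points have codimension at least two, and a general choice avoids this for all such $a$ at once. The finitely many singular fibers are normal, and Bertini's theorem applies to them. Thus every $\cX_a$ is a surface with isolated singularities.

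A further general quartic cuts a smooth curve on all but finitely many $\cX_a$. Another cuts a smooth curve on those that remain. Their pencil satisfies the second condition.

Complex points are dense in the space of quartics over $k$. So we may assume that the pencil on $\cX_k$ is a Lefschetz pencil, with smooth member at $\infty$. By the Hodge index theorem, a decomposition $D_1+D_2$ of a quartic section has $D_1\cdot D_2\ge2$. Hence the members, which have at most one node, are irreducible. The exceptional curves are sections with self-intersection $-1$.

If $h$ is the genus of the members, the number of singular ones is
$$\chi_{\mathrm{top}}(\cX_k)+16\deg(\cX_k)+4h-4.$$
It is positive because $b_1(\cX_k)\le2h$. It is even because $c_2(\cX_k)$ is restricted from $\cZ_k$, and the class of $\cX_k$ is divisible by four.
\end{proof}

\subsection{A Bertini theorem}
\begin{theo} \label{theo:main}
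Let $\cZ\ra S$ be flat and projective, with smooth generic fiber and normal connected fibers of positive dimension. Then there exist a finite cover $S'\ra S$ by a smooth connected curve, a flat projective family $\cC\ra S'$, and a morphism $\cC\ra\cZ$ over $S$, such that:
\begin{itemize}
\item{every fiber of $\cC\ra S'$ is a nodal curve of compact type;}
\item{the general fiber is smooth, and its fundamental group surjects onto that of the corresponding fiber of $\cZ$.}
\end{itemize}
\end{theo}
\begin{proof}
Replacing $\cZ$ by $\cZ\times\bP^2$, we may apply Proposition~\ref{prop:cut} and then Theorem~\ref{theo:pencil}. All the data are defined over a finite extension $F_0$ of $K(\xi)$ contained in $F$. Let $Y$ be the normalization of $S\times\bP^1$ in $F_0$, and let $\Gamma_Y\subset Y$ be the preimage of $\Gamma$. The curve $C$ gives a rational map to the coarse moduli space
$$\mu:Y\times\bP^1_{\lambda}\dashrightarrow\overline{M}_g,$$
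which is regular in codimension one. Let $O$ be the open set where $\mu$ is regular and takes values in $M_g^{ct}$.

By Theorem~\ref{theo:pencil}(2), the set $O$ contains the generic fiber $\bP^1_{F_0}$. So it contains $Y^{\circ}\times\bP^1$ for a dense open $Y^{\circ}\subset Y$. Shrink $Y^{\circ}$ so that the pencil specializes at each of its points, and parts (1) and (3) of the theorem hold there.

Every curve $\Gamma'\subset\Gamma_Y$ dominates $S$. Its valuation therefore extends to a place of $F/k$ over some $\xi_i$. By Theorem~\ref{theo:pencil}(4), the set $O$ contains the generic point of $\Gamma'\times\bP^1$. Hence $O$ meets $\{b\}\times\bP^1$ for all but finitely many $b\in\Gamma_Y$.

Let $S'\subset Y$ be a general hyperplane section. It is smooth, connected, and finite over $S$. It meets $Y^{\circ}$ and avoids the finitely many exceptional points just found. Write $K'=\bC(S')$. Each $\lambda\in K'$ gives a morphism
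$$\mu_{\lambda}:S'\ra\overline{M}_g,$$
which takes $S'\cap Y^{\circ}$ into $M_g^{ct}$. We claim that for each of the finitely many $b\in S'\setminus Y^{\circ}$, the condition $\mu_{\lambda}(b)\in M_g^{ct}$ holds on a nonempty $b$-adically open set of $\lambda$.

If $b\in\Gamma_Y$, it suffices that $(b,\lambda(b))\in O$. Suppose that $b\notin\Gamma_Y$. Then the curve $H_{\xi}$ over $K'$ has good reduction at $b$. Restrict $\mu$ to a morphism $\bP^1_{K'}\ra(\overline{M}_g)_{K'}$. Its value at $\infty$ is a curve of compact type. All of its components of positive genus have Jacobians with potentially good reduction at $b$, by Theorem~\ref{theo:pencil}(3) and Proposition~\ref{prop:cyclic}. So this value specializes to a point of $M_g^{ct}$. By continuity in the $b$-adic topology, the same holds for every $\lambda$ with a pole of large order at $b$. This proves the claim.

By weak approximation, choose $\lambda\in K'$ satisfying all these conditions and avoiding the critical values of the resolved pencil over $K'$. The normalization of $C_{\lambda}$ is a curve of genus $g$ over $K'$, with a morphism to $\cZ$, and it has compact reduction at every point of $S'$. After a further finite base change it extends to a family of stable maps \cite{FP}. The fibers of this family are of compact type.

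It remains to check the statement on fundamental groups. For a fibration of a smooth projective surface over $\bP^1$ with connected fibers and a section, the fundamental group of a smooth fiber surjects onto that of the surface \cite[Lem.~1.5]{Nor}. By Theorem~\ref{theo:pencil}(1), this applies to our pencil at a general point of $S'$. Finally, $\pi_1(\cX_a)\ra\pi_1(\cZ_a)$ is surjective for general $a$, by the Lefschetz hyperplane theorem.
\end{proof}

\begin{rema}
Some hypothesis on the special fibers is needed. Suppose $\cZ\ra S$ is a family of curves acquiring a nonseparating node. The Jacobian of any curve dominating its generic fiber has a quotient without potentially good reduction, so the conclusion fails.
\end{rema}

\subsection{Abelian schemes}
\begin{theo} \label{theo:abelian}
Let $\cA\ra S$ be an abelian scheme over a smooth connected complex curve. There are a finite cover $S'\ra S$, a generically smooth family $\cC\ra S'$ of curves of compact type, and a surjective homomorphism of abelian schemes
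$$\Pic^0_{\cC/S'}\ra\cA\times_SS'.$$
\end{theo}
\begin{proof}
An abelian scheme over a smooth curve is projective \cite[XI.1.4]{Ray}, so Theorem~\ref{theo:main} applies. As the fibers of $\cC$ are of compact type, $\Pic^0_{\cC/S'}$ is an abelian scheme \cite[\S\S 9.2, 9.4]{BLR}. The morphism $\cC\ra\cA$ induces a homomorphism on generic fibers, and it extends over $S'$ by the N\'eron mapping property. It is surjective on the first homology of a general fiber, hence surjective.
\end{proof}

Taking for $S$ the locus of good reduction, we obtain:
\begin{coro}
An abelian variety over the function field of a complex curve is, after a finite extension, a quotient of a Jacobian with the same places of bad reduction.
\end{coro}

Polarizable integral variations of Hodge structure of type $\{(1,0),(0,1)\}$ on $S$ correspond to abelian schemes \cite[4.4.3]{Del}. Thus we also have:
\begin{coro}
Let $\mathbb V$ be such a variation on a compact Riemann surface. After pullback to a finite cover, $\mathbb V_{\bQ}$ is a direct summand of the first cohomology of a complete, generically smooth family of curves of compact type. In particular, its connected monodromy group is a quotient of that of a complete curve in some $M_g^{ct}$.
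\end{coro}

\end{document}
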